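\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mf}{\mathfrak}
\newcommand{\pow}[1]{[\![#1]\!]}
\newcommand{\ps}{\langle p\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\coh}{coh}

\title{Iterated power operations and the commutativity of the Brown--Peterson spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Adem relations impose an identity on the power operation of a $p$-typical coordinate. We use it to show that the Brown--Peterson spectrum is not an $E_{10}$-algebra at the prime $2$ and is not an $E_{2p+4}$-algebra at an odd prime $p$. At odd primes the same holds for $BP\langle 3\rangle$. In the other direction, we show that $BP$ is an $E_5$-algebra over $MU$ at every prime. At the prime $2$ this is the best possible result over $MU$.
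\end{abstract}

\section{Introduction}

May asked whether the Brown--Peterson spectrum is an $E_\infty$-algebra. Lawson \cite{Law} and Senger \cite{Sen} showed that it is not, which leaves the following question from \cite{Sen}.

\begin{prob}\label{prob:main}
What is the largest integer $n=\coh(p)$ such that the $p$-local spectrum $BP$ has an $E_n$-algebra structure?
\end{prob}

The known bounds are $4\le\coh(p)\le 2p^2+3$. We improve both of them at every prime, proving that
\[
5\le\coh(2)\le 9,\qquad 5\le \coh(p)\le 2p+3\quad\text{for $p$ odd}.
\]
We do not determine $\coh(p)$ exactly. We do solve the corresponding problem for $MU$-algebra structures at the prime $2$.

\subsection{Background}

Basterra--Mandell constructed an $E_4$-algebra structure on $BP$ in \cite{BM13}. Lawson excluded $E_{12}$-structures at $p=2$ by calculating a secondary operation in the dual Steenrod algebra, and Senger extended his method to exclude $E_{2(p^2+2)}$-structures at odd primes. Both arguments detect $v_4$, so they apply to $BP\langle n\rangle$ only for $n\ge4$. The case of $BP\langle3\rangle$ is posed as a question in \cite{Sen}. There is also a line of work on the commutativity of $p$-typical orientations, beginning with Johnson--Noel \cite{JN} and recently extended by Sukarto \cite{Suk}.

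Our first result concerns arbitrary multiplications on the spectra in question.

\begin{thm}[Section~\ref{sec:no}]\label{thm:no}
Let $(k,N)=(10,30)$ if $p=2$, and let $(k,N)=(2p+4,\,4(p^3-1))$ if $p$ is odd. The spectrum $\tau_{\le N}BP^\wedge_p$ has no $E_k$-algebra structure.

Consequently there is no $E_k$-algebra structure on $BP$, on any generalized $BP\langle n\rangle$ with $n\ge4$ (if $p=2$) or $n\ge3$ (if $p$ is odd), or on their $p$-completions.
\end{thm}

Lawson also asked how commutative $BP$ can be as an $MU$-algebra \cite[\S1.3]{Law}.

\begin{thm}[Sections~\ref{sec:yes} and \ref{sec:sharp}]\label{thm:yes}
At every prime, $BP$ has the structure of an $E_5$ $MU_{(p)}$-algebra extending its usual homotopy ring structure. At $p=2$ it has no $E_6$ $MU_{(2)}$-algebra structure.
\end{thm}

\subsection{Remarks on obstruction theory}

At $p=2$, Lawson's obstruction theory \cite{Law2} produces two first candidate classes, $v_3^2R^{19}R^9y$ and $v_4R^{21}R^9y$, and \cite{Law} shows that the second is a true obstruction. Our identity at $p=2$ is a form of that obstruction, built on the same Adem relation. What is new there is that we extract it from an $E_{10}$-structure. At odd primes our obstruction has the shape of the first candidate: it is quadratic in $v_3$. This is what makes the bound linear in $p$ and brings in $BP\langle3\rangle$.

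Several of our tools are borrowed. The ring $W$ below is due to Hahn--Raksit--Wilson \cite{HRW}. Calculating power operations through isogenies over a small quotient of $BP_*$ follows \cite{JN} and \cite[Appendix A]{Law}. The link between commutativity of a quotient ring and a power operation on its ideal goes back to Strickland \cite{Str}. The existence proof follows the strategy of Basterra--Mandell, carried out relative to $MU$ as in the work of Hahn--Wilson on $BP\langle n\rangle$ \cite{HW}. The nonexistence clause of Theorem~\ref{thm:yes} is a direct consequence of a calculation in \cite{Law}.

\subsection{Further questions}

We do not know whether the upper bounds are attained, or even whether $\coh(p)$ is unbounded.

\begin{prob}
Is $BP$ an $E_9$-algebra at the prime $2$, and an $E_{2p+3}$-algebra at odd primes?
\end{prob}

By Theorem~\ref{thm:yes}, at $p=2$ no improvement on $E_5$ can be $MU$-linear. Our methods also say nothing about $BP\langle 3\rangle$ at $p=2$.

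\subsection{Outline of proof}

The $E_\infty$-algebra $W$ maps to every $E_{2m}$-algebra with even homotopy. In Section~\ref{sec:power} we expand the power operation on a $p$-typical coordinate of $W$, obtaining elements $y_j\in W_*$. The symmetry of the iterated operation forces a power operation $Q_m$ on $y_{p+1}$ to involve $v_3^2$, or $v_4$ when $p=2$. In $BP$ the image of $y_{p+1}$ is a polynomial in $v_1$ and $v_2$, on which $Q_m$ cannot take such a value.

The operation $Q_m$ is not defined for $E_{2m}$-algebras, so this is not yet a contradiction. In Section~\ref{sec:centers} we recover enough of it from the $E_{2m+1}$-structure on the center of $W$.

For existence we construct $BP$ as a quotient of $MU$, one Postnikov stage at a time. Section~\ref{sec:bar} shows that the relevant fivefold bar construction is even in a range, so no obstruction arises. Section~\ref{sec:app} assembles the proofs.

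\subsection{Terminology}

We write $H=H\F_p$ and $q=2p-2$. Degrees are homological, and an element of degree $jq$ has \emph{weight} $j$. A spectrum or graded group is \emph{even} if it has no elements of odd degree. We fix
\[
(m,h,e)=\begin{cases}(5,4,2)&p=2,\\ (p+2,3,3)&p\text{ odd},\end{cases}
\qquad k=2m,\qquad N=(e-1)(2p^h-2).
\]
These agree with Theorem~\ref{thm:no}, and in both cases
\begin{equation}\label{eq:N}
N=p(2p+1)q+mq,\qquad mq=k(p-1)<2p^h-2 .
\end{equation}

\subsection{Framework}

We use $E_n$-algebras in the sense of \cite{HA}. Spectra are $p$-complete in Sections~\ref{sec:power}, \ref{sec:centers} and \ref{sec:no}, and $p$-local elsewhere.

\section{Power operations}\label{sec:power}

\subsection{An even $E_\infty$-algebra}

Let $W$ be the completed Thom spectrum of the infinite loop map $\Omega^\infty\Sigma^2MU\to\Omega^\infty\Sigma^2ku=BU$. By \cite[\S3.2]{HRW}, there is a map of homotopy ring spectra $MU\to W$ making $W$ a free module on classes of even degree. It is connective and of finite type, with $W_0=\Z_p$.

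\begin{prop}\label{prop:cells}
As an $E_k$-algebra, $W$ is built from the sphere by attaching even-dimensional cells. In particular it has an $E_k$-map to every even $E_k$-algebra.
\end{prop}

\begin{proof}
The space $\Omega^\infty\Sigma^{k+2}MU$ is $(k+1)$-connected and has free even homology \cite{Wil}, so it has a CW structure with only even cells. The functor sending a $k$-connected space over $B^kBU$ to the Thom spectrum of its $k$-fold loop space preserves colimits \cite{ACB}. It turns an $(n+k)$-cell into an $E_k$-cell of dimension $n$.
\end{proof}

Fix a $p$-typical orientation $x$ of $W$, with formal group law $F$ and Hazewinkel elements $v_n\in W_*$. Put $v_0=p$ and $\ps(\alpha)=[p](\alpha)/\alpha$.

\subsection{The total power operation}

Choose a Thom class for the reduced complex permutation representation of $\Sigma_p$, restricting to the standard generator on a fiber. Let $\chi\in W^q(B\Sigma_p)$ be its Euler class. Extended powers give natural operations
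\[
P\colon \widetilde W^{2n}(X)\to \widetilde W^{2pn}(X\wedge B\Sigma_{p+}),
\]
and likewise for any $E_\infty$ $W$-algebra. They have the following standard properties \cite[Chapter VIII]{BMMS}.
\begin{enumerate}
\item[(P1)] $P$ is multiplicative and restricts to the $p$th power on $X$. It is additive modulo transfers. In $W^*(BC_p)=W_*\pow\alpha/[p](\alpha)$, the transfer ideal is generated by $\ps(\alpha)$.
\item[(P2)] On the generator of $\widetilde W^{2j}(S^{2j})$, $P$ is multiplication by $\chi^j$.
\item[(P3)] Multiplying the Thom class by a unit $\eta$ multiplies $P$ on $\widetilde W^{2n}(X)$ by $\eta^n$.
\item[(P4)] Let $V=C_p\times C_p$. There is a unit $\eta\in W^0(BV)$ such that, for all $a\in\widetilde W^{2n}(X)$, the class $\eta^{-n}P(P(a))\in\widetilde W^*(X\wedge BV_+)$ is fixed by $GL_2(\F_p)$.
\end{enumerate}
Property (P4) is the source of the Adem relations. It holds because, up to the choice of Thom class, $PP$ is the $p^2$th extended power restricted along the regular embedding $V\subset\Sigma_{p^2}$.

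By the Atiyah--Hirzebruch spectral sequence, every element of $W^*(B\Sigma_p)$ is a power series in $\chi$. For even $a\in W_*$ we choose an expansion $P(a)=\sum_i Q_i(a)\chi^i$. Restricted to $C_p$, the class $\chi$ is a series in $\alpha^{p-1}$ whose leading coefficient is $-1$ mod $p$.

Let $\mathcal A$ be the image of $W^*(B\Sigma_p)$ in $W^*(BC_p)/\ps(\alpha)$. Then $P\colon W_*\to\mathcal A$ is a ring map, and $\phi(x)=P(x)$ is a homomorphism from $F$ to $F'=P_*F$. Both laws are $p$-typical, so
\[
\phi(x)=\sum_{i\ge0}{}^{F'}a_ix^{p^i},\qquad a_i\in\mathcal A
\]
by \cite[Appendix A2.1]{Rav}. By (P2), $a_0=\chi$. By (P1), $a_1\equiv1$ and $a_i\equiv0$ mod $\chi$ for $i\ge2$. Using (P3), we rescale the Thom class once and for all so that $a_1=1$. We choose expansions
\[
a_2=\sum_{j\ge1}y_j\chi^j,\qquad a_3=\sum_{j\ge1}z_j\chi^j .
\]
Here $y_j\in W_*$ has weight $p+j$ and $z_j\in W_*$ has weight $p^2+p+j$.

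\subsection{A ring that detects the Adem relations}

Let $\bar R=\Z_p[v_1,u]/\mf m^e$, where $\mf m=(p,v_1,u)$ and $|u|=|v_h|$. For the rest of Section~\ref{sec:power}, suppose we are given a graded ring map
\[
g\colon W_*\to\bar R,\qquad v_1\mapsto v_1,\quad v_h\mapsto u,\quad v_n\mapsto0\ \text{ for all other }n\ge2 .
\]
Write $\bar g\colon W_*\to\F_p[u]/u^e$ for its reduction mod $(p,v_1)$.

Over $\bar R$ we have $\ps(\alpha)=G(\alpha^{p-1})$ for a polynomial $G$ with
\[
G(X)\equiv p+v_1X+uX^{(p^h-1)/(p-1)}\mod\mf m^2 .
\]
Define
\[
r_1=G(\alpha^{p-1}),\qquad r_2=\frac{G(\beta^{p-1})-G(\alpha^{p-1})}{\beta^{p-1}-\alpha^{p-1}},\qquad
\Gamma=\bar R[\alpha,\beta]/(r_1,r_2),
\]
and put $\mf n=\mf m\Gamma$. Since $W$ is a free $MU$-module, $W^*(BV)$ is the quotient of $W_*\pow{\alpha,\beta}$ by $[p](\alpha)$ and $[p](\beta)$. So $g$ induces a map $W^*(BV)\to\Gamma$.

\begin{lem}\label{lem:Gamma}
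The $\mf n$-adic associated graded ring of $\Gamma$ is $\F_p[u,\alpha,\beta]/u^e$. The action of $GL_2(\F_p)$ on $W^*(BV)$ descends to $\Gamma$, fixes $\bar R$, and induces the linear action on $\F_p[\alpha,\beta]$.
\end{lem}

\begin{proof}
Lift $r_1$ and $r_2$ to $\Z_p[v_1,u,\alpha,\beta]$. Their $\mf m$-adic initial forms in $\F_p[v_0,v_1,u,\alpha,\beta]$ are a regular sequence that eliminates $v_0$ and $v_1$. This gives the first claim. It follows that any element with nonzero image in $\Gamma/\mf n$ is a non-zero-divisor.

Let $\Gamma_0=\bar R[\alpha,\beta]/([p](\alpha),[p](\beta))$ and $\Delta=\alpha\beta^p-\alpha^p\beta$. In $\Gamma_0$ we have $\Delta r_1=\Delta r_2=0$, and $\Delta$ is a non-zero-divisor in $\Gamma$. Hence $\Gamma$ is the image of $\Gamma_0$ in $\Gamma_0[\Delta^{-1}]$. Modulo the nilpotent ideal $\mf m$, the group acts linearly and preserves $\Delta$ up to a scalar. It therefore acts on this localization.
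\end{proof}

In particular $\mf n^e=0$, and all elements of positive degree lie in $\mf n$.

We now calculate in $\Gamma$. The symbols $\phi$, $F'$, $a_i$, $v_n'=P(v_n)$ and $\chi_1=\chi$ refer to the operation $P$ with variable $\alpha$. Modulo $\mf n$ we have $\phi(x)\equiv\chi_1x+x^p$ and $\chi_1\equiv-\alpha^{p-1}$.

This operation also gives a ring map $W_*\pow\beta/[p](\beta)\to\Gamma$. It sends $\beta$ to the non-zero-divisor $\phi(\beta)$, so it kills $\ps(\beta)$. We may therefore apply it to the data $\phi,F',a_i,v_n',\chi$ written in the variable $\beta$. We call the results $\phi',F'',a_i',v_n'',\chi_2$. Then $\phi'\colon F'\to F''$ is a homomorphism, $PP(x)=\phi'(\phi(x))$, and
\begin{equation}\label{eq:a2}
a_2'=\sum_{i\ge0,\ j\ge1}g(Q_iy_j)\chi_1^i\chi_2^j .
\end{equation}

Modulo $\mf n$ we have $\chi_2\equiv-(\beta^p-\alpha^{p-1}\beta)^{p-1}$. By Dickson's theorem \cite{Dic}, the invariants in $\F_p[\alpha,\beta]$ form the polynomial ring on the coefficients of $\phi'\phi$, namely
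\[
d=\chi_1\chi_2\quad\text{and}\quad d'=\chi_2+\chi_1^p .
\]
These have weights $-(p+1)$ and $-p$.

\begin{lem}\label{lem:v}
Modulo $\mf n^2$, we have $v''_{h-2}\equiv u\chi_1\chi_2$ and $v''_n\equiv0$ for $n\ge h-1$. If $p$ is odd, then $v_1\equiv-u\chi_2^{p+1}$ modulo $(\mf n^2,\chi_1^{p^2})$.
\end{lem}

\begin{proof}
Modulo $\mf n^2$ we have $[p]_F(x)\equiv\sum v_nx^{p^n}$, and similarly for $F'$ and $F''$. Since $\phi$ and $\phi'$ commute with the $p$-series, comparing coefficients of $x^{p^{n+1}}$ gives
\[
\chi_1v_{n+1}\equiv v_n'+\chi_1^{p^{n+1}}v'_{n+1},\qquad
\chi_2v'_{n+1}\equiv v_n''+\chi_2^{p^{n+1}}v''_{n+1}\qquad(n\ge0).
\]
All terms vanish for large $n$ by degree. Descending induction gives $v_n'\equiv0$ for $n\ge h$ and $v'_{h-1}\equiv u\chi_1$, and then the claims about $v_n''$.

For odd $p$ we also get $v_1'\equiv-u\chi_1^{p^2+1}$. The two relations for $n=0$ give
\[
\chi_1v_1-\chi_1^pv_1'\equiv p\equiv\chi_2v_1'-\chi_2^pv_1''.
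\]
Now cancel $\chi_1$ in $\mf n/\mf n^2=u\F_p[\alpha,\beta]$.
\end{proof}

\subsection{The main identity}

Put $c_n(A,B)=((A+B)^{p^n}-A^{p^n}-B^{p^n})/p$. For the law $F''$ we have
\[
A+_{F''}B=(A+B)+_{F''}w_1(A,B)+_{F''}w_2(A,B)+_{F''}\cdots,
\]
where $w_n$ is homogeneous of degree $p^n$ in $A$ and $B$. Taking logarithms in the universal case shows that
\[
w_1=-v_1''c_1,\qquad w_2\equiv-v_2''c_2\mod (v_1'')^{p+1}.
\]
Note also that $c_2(A,B)\equiv c_1(A^p,B^p)$ mod $p$.

\begin{thm}\label{thm:identity}
If $p=2$, then $\bar g(Q_5y_3)+\bar g(Q_3y_4)=u$. If $p$ is odd, then $\bar g(Q_{p+2}y_{p+1})=-u^2$.
\end{thm}

\begin{proof}
Define $s_n\in\Gamma$ by
\[
\sum_n{}^{F''}s_nx^{p^n}=PP(x)=\sum_{i,j}{}^{F''}a_i'a_j^{p^i}x^{p^{i+j}} .
\]
By (P4), both $\eta^{-1}PP(x)$ and the law $\eta^{-1}F''(\eta X,\eta Y)$ have invariant coefficients. Hence each $\eta^{-1}s_n$ is invariant. We have $s_2\equiv1$ mod $\mf n$, so $s_2$ is a unit and each $s_n/s_2$ is invariant.

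The coefficients on the right, grouped by $i+j=0,1,2,3$, are
\[
\chi_1\chi_2;\qquad \chi_2,\ \chi_1^p;\qquad 1,\ \chi_2a_2,\ \chi_1^{p^2}a_2';\qquad
\chi_2a_3,\ a_2^p,\ a_2',\ \chi_1^{p^3}a_3'.
\]
Adding the second group carries $w_1=w_1(\chi_2,\chi_1^p)$ into the third and $w_2=w_2(\chi_2,\chi_1^p)$ into the fourth. All terms of the third group other than $1$ lie in $\mf n$. Since $\mf n^3=0$, that group carries $-v_1''$ times their sum into the fourth. Finally $a_2^p=0$, because $p\ge e$. Thus $s_0=\chi_1\chi_2$ and
\begin{equation}\label{eq:s3}
s_3=a_2'+\chi_2a_3+\chi_1^{p^3}a_3'+w_2-v_1''\bigl(w_1+\chi_2a_2+\chi_1^{p^2}a_2'\bigr).
\end{equation}
This element has weight $p^2$.

\emph{The case $p=2$.} Here $\mf n^2=0$, so the last term of \eqref{eq:s3} vanishes and $s_3/s_2=s_3$. Thus $s_3=u\Phi$ for an invariant polynomial $\Phi$ of weight $-11$. Such a polynomial is a linear combination of
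\[
d(d')^4=\chi_1\chi_2^5+\chi_1^9\chi_2\quad\text{and}\quad d^3d'=\chi_1^3\chi_2^4+\chi_1^5\chi_2^3 .
\]
So the coefficients of $\chi_1^3\chi_2^4$ and $\chi_1^5\chi_2^3$ in $s_3$ agree.

The only nonzero element of $\bar R$ of weight greater than $1$ is $u$. Hence $\chi_2a_3$ and $\chi_1^8a_3'$ are divisible by $\chi_1^8$ and contribute to neither coefficient. By Lemma~\ref{lem:v},
\[
w_2=u\chi_1\chi_2\cdot\chi_1^4\chi_2^2=u\chi_1^5\chi_2^3.
\]
By \eqref{eq:a2}, the two coefficients are therefore $\bar g(Q_3y_4)$ and $\bar g(Q_5y_3)+u$.

\emph{The case of odd $p$.} We work modulo $\chi_1^{p+3}$, noting that $p+3\le p^2$. The ring $\bar R$ is spanned by $1,v_1,v_1^2,u,v_1u,u^2$. For $j\le p+2$ the weight of $y_j$ lies strictly between those of $v_1^2$ and $u$, so $a_2\equiv0$. Since $v_2''\in\mf n^2$, the term $w_2$ depends only on $c_2$ mod $p$, and is divisible by $\chi_1^{p^2}$. By Lemma~\ref{lem:v},
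\[
-v_1''w_1=(v_1'')^2c_1(\chi_2,\chi_1^p)\equiv u^2\chi_1^{p+2}\chi_2^{p+1}.
\]

What remains of \eqref{eq:s3} is $a_2'+\chi_2a_3$. This is a sum of terms $r\chi_1^i\chi_2^j$, with $j\ge1$ and with $r\in\bar R$ of weight $p^2+pj+i$. For $i\le p+2$, the possible terms are multiples of
\[
u\chi_1\chi_2,\qquad v_1u\chi_1^2\chi_2,\qquad u^2\chi_1^2\chi_2^{p+2},\qquad u^2\chi_1^{p+2}\chi_2^{p+1}.
\]
The first is $us_0$. By Lemma~\ref{lem:v}, the second is congruent to the negative of the third. The fourth occurs only in $a_2'$, with coefficient $\mu$ defined by $\bar g(Q_{p+2}y_{p+1})=\mu u^2$. So there are $c\in\Z_p$, $\kappa\in\F_p$ and $\gamma\in\Gamma$ with
\[
s_3-cus_0=u^2\bigl(\kappa\chi_1^2\chi_2^{p+2}+(1+\mu)\chi_1^{p+2}\chi_2^{p+1}\bigr)+\chi_1^{p+3}\gamma .
\]

The weight $p^2+p+3$ of $\gamma$ exceeds that of $u$, so $\gamma\in\mf n^2$. Hence $s_3-cus_0$ lies in $\mf n^2$ and equals the invariant element $(s_3-cus_0)/s_2$. It is therefore $u^2\Phi$ for an invariant polynomial $\Phi$ of weight $-(p^2+2p+2)$. The only monomial in $d$ and $d'$ of that weight is
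\[
d^2(d')^p=\chi_1^2\chi_2^{p+2}+\chi_1^{p^2+2}\chi_2^2 .
\]
Comparing modulo $\chi_1^{p+3}$ in $\F_p[\alpha,\beta]$ gives $1+\mu=0$.
\end{proof}

\section{Centers and the top operation}\label{sec:centers}

\subsection{Centralizers}

For a map $\psi\colon A\to B$ of $E_k$-algebras, let $Z(\psi)$ be its centralizer, and put $Z(A)=Z(\mathrm{id}_A)$. We use the following facts from \cite[\S\S5.3.1, 7.3.5]{HA} and \cite{Fra}.
\begin{itemize}
\item The center $Z(A)$ is an $E_{k+1}$-algebra. There are natural $E_k$-maps $Z(A)\to Z(\psi)\leftarrow Z(B)$ and an evaluation map $Z(\psi)\to B$.
\item If $A$ is an $E_{k+1}$-algebra, then evaluation $Z(A)\to A$ has a section which is an $E_{k+1}$-map.
\item The fiber of $Z(\psi)\to B$ is $\Hom_A(\Sigma^kL_A,B)$, naturally in $B$. Here $L_A$ is the $E_k$-cotangent complex, and maps are taken in $E_k$-$A$-modules.
\end{itemize}

Let $\Conf$ be the space of ordered configurations of $p$ points in $\mathbb R^{k+1}$. Put $D(X)=\Conf_+\wedge_{C_p}X^{\wedge p}$. An element $z\in\pi_nZ(A)$ determines a map $D(z)\colon D(S^n)\to Z(A)$.

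\begin{lem}\label{lem:kernel}
If $z$ maps to zero in $Z(\psi)$, so does $D(z)$. If $z$ evaluates to zero in $A$, so does $D(z)$.
\end{lem}

\begin{proof}
Regard $\psi$ as an object of the arrow category of $E_k$-algebras. By the universal property of centralizers, the centralizer of its identity map is the pullback $Z_\psi=Z(A)\times_{Z(\psi)}Z(B)$. By \cite[5.3.1.8]{HA} this is the center of the object $\psi$. It is thus an $E_{k+1}$-algebra acting on both $A$ and $B$, so both projections are $E_{k+1}$-maps.

If $z$ vanishes in $Z(\psi)$, it lifts to a class $z'\in\pi_nZ_\psi$ with zero image in $Z(B)$. Then $D(z')$ maps to $D(z)$ in $Z(A)$ and to zero in $Z(B)$. This proves the first claim. For the second, apply the same argument to the unit map $\mathbb S\to A$, whose centralizer is $A$.
\end{proof}

\subsection{Rigidity of the coefficients}

Let $U=S^k\otimes W$ be the tensor in $E_\infty$-algebras, regarded as a $W$-algebra through the basepoint. By \cite{Sch}, it is equivalent to $W\wedge(\Omega^\infty\Sigma^{k+2}MU)_+$, a free $W$-module on even classes. The map $S^k_+\wedge W\to U$ defines a derivation $\sigma\colon W_n\to U_{n+k}$.

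Let $I\subset W_*$ be the ideal generated by $p$ and by the elements whose degree is a positive multiple of $q$.

\begin{lem}\label{lem:rigid}
For $2\le j<m$ we have $\sigma(y_j)\in IU_*$.
\end{lem}

\begin{proof}
Let $B=U^{S^k}$, so that $B_*=U_*[\epsilon]/\epsilon^2$ with $|\epsilon|=-k$. There are two $E_\infty$-maps $W\to B$. One is constant, and we use it to regard $B$ as a $W$-algebra. The other is the tautological map $\iota$, with $\iota(a)=a+\epsilon\sigma(a)$.

The orientations $x$ and $\tilde x=\iota(x)$ are $p$-typical and agree mod $\epsilon$. Hence
\[
x=\tilde x+_F\sum_{i\ge1}{}^F\epsilon t_i\tilde x^{p^i}
\]
for some $t_i\in U_*$.

We calculate over $(B_*/IB_*)[\alpha]/\alpha^{m(p-1)}$. In this ring $\ps(\alpha)=0$ and $\chi=-\alpha^{p-1}$. For degree reasons $F$ and $F'$ are additive, and $\phi(x)=\chi x+x^p$. By (P2) we have $P(\epsilon)=\chi^m\epsilon=0$, so $P$ kills all multiples of $\epsilon$. Therefore
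\[
P(\tilde x)=P(x)=\chi\tilde x+(1+\chi\epsilon t_1)\tilde x^p+\chi\epsilon t_2\tilde x^{p^2}+\cdots .
\]

By (P3) and naturality, on classes of cohomological degree $2n$ we have $\iota P=\eta^nP\iota$ for a unit $\eta\equiv1$ mod $\epsilon$. So $\iota(F')$ is also additive, and the coefficient of $\tilde x^{p^2}$ gives $\iota(a_2)=\chi\epsilon t_2$. On the other hand $y_j\in I$, so
\[
\iota(a_2)=\sum_j\iota(y_j)\iota(\chi)^j=\epsilon\sum_j\sigma(y_j)\chi^j .
\]
Comparing coefficients of $\chi^j$ proves the lemma.
\end{proof}

\subsection{The top operation}

Let $M=\tau_{\le N}k(h)$ be the truncation of connective Morava $K$-theory. It is a homotopy ring spectrum with $M_*=\F_p[u]/u^e$.

Suppose $f\colon W\to R$ is an $E_k$-map to an even $E_k$-algebra and is surjective on homotopy groups. Suppose also that $R\to M$ is a map of homotopy ring spectra, and that the composite $\bar f\colon W\to M$ sends $v_h$ to $u$ and the other $v_n$ to zero.

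By \eqref{eq:N}, $\ps(\alpha)$ vanishes in $M_*[\alpha]/\alpha^{m(p-1)+1}$. So the functions $\bar fQ_i$ for $i\le m$ are well defined and additive, and they satisfy the Cartan formula.

\begin{prop}\label{prop:top}
Let $y\in W_n$ satisfy $f(y)=0$.
\begin{enumerate}
\item If $p=2$ and $n=12$, then $\bar f(Q_3y)=0$.
\item If $n=(2p+1)q$ and $\sigma(y)\in IU_*$, then $\bar f(Q_my)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $i=3$ in the first case and $i=m$ in the second, so that $pn+iq=N$. Since $iq<|u|$, for any space $X$ we have
\[
M^{-pn}(X)=H^{iq}(X;\F_p)\,u^{e-1}.
\]
For $X$ over $BC_p$, the image of $P(y)$ in this group is $\bar f(Q_iy)\chi^i$.

In the first case take $X=\mathbb{RP}^9$, the space of unordered pairs of distinct points in $\mathbb R^{10}$. Since $f$ is an $E_{10}$-map and $f(y)=0$, the class $P(y)$ vanishes in $R^*(X)$. As $\chi^3\ne0$ in $H^6(X;\F_2)$, the claim follows.

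In the second case take $X=\Conf/C_p$. Cohen showed that $H^*(BC_p;\F_p)\to H^*(X;\F_p)$ is injective in degrees at most $k(p-1)=mq$ \cite[III.5]{CLM}. By the Thom isomorphism, it therefore suffices to show that $D(S^n)\to W\to M$ is null.

Let $Z=Z(W)$ be the $E_k$-center, and regard $y$ as an element of $Z_n$. Write $\theta$ for the composite $Z\to W\to R\to M$, which also factors through $Z(f)$. We must show that $\theta D(y)=0$.

\emph{Step 1: splitting $y$.} The image of $y$ in $Z(f)$ evaluates to $f(y)=0$, so it comes from $\pi_n\Hom_W(\Sigma^kL_W,R)$. The module $\Sigma^kL_W$ has even cells by Proposition~\ref{prop:cells}, and the fiber of $f$ is even. So this class lifts to $\pi_n\Hom_W(\Sigma^kL_W,W)$. Let $\delta\in Z_n$ be the image of the lift, and put $\tilde y=y-\delta$.

Then $\delta$ evaluates to zero in $W$, and $\tilde y$ maps to zero in $Z(f)$. By Lemma~\ref{lem:kernel}, $\theta D(\delta)=\theta D(\tilde y)=0$.

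\emph{Step 2: the cross terms.} The spectrum $D(S^n\vee S^n)$ is the wedge of two copies of $D(S^n)$ and some copies of $\Conf_+\wedge S^{pn}$. Hence $D(y)-D(\tilde y)-D(\delta)$ is a sum of maps factoring through the operations $\Conf_+\wedge S^{pn}\to Z$ given by words of length $p$ in $\tilde y$ and $\delta$.

The spectrum $\Sigma^\infty_+\Conf$ is a wedge of spheres. On these spheres, such an operation is given by products of iterated Browder brackets of the letters \cite[Chapter III]{CLM}. The bracket has even degree $k$, satisfies the Jacobi identity, and is a derivation in each variable. It suffices to show that $\theta$ kills all these products.

A product with at least two factors has degree less than $N=pn+(p-1)k$, and each factor has positive degree. All such products vanish in $M_*$.

It remains to treat a single bracket of length $p$. Substitute $\tilde y=y-\delta$ and expand. A bracket involving only $\delta$ factors through $D(\delta)$, so $\theta$ kills it. By the Jacobi identity, every other bracket is a linear combination of elements
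\begin{equation}\label{eq:bracket}
\ad_{\zeta_1}\cdots\ad_{\zeta_{p-1}}(y),\qquad \zeta_l\in\{y,\delta\}.
\end{equation}

\emph{Step 3: the brackets.} Because $W\to Z$ is an $E_{k+1}$-map, $Z$ is a module over the enveloping algebra $\int_{S^k}W\simeq U$; see \cite{Fra} and \cite[5.5.3.8]{HA}. This action extends the action of $W$, and $[y,\zeta]=\pm\sigma(y)\cdot\zeta$.

By hypothesis, $[y,\zeta]$ is then a sum of terms $rw$ with $w\in Z_*$, where $r\in W_*$ is either $p$ or an element whose degree is a positive multiple of $q$. Since $U$ is connective, $|r|\le n+k$. By the Leibniz rule, \eqref{eq:bracket} is a sum of multiples of elements $r'$ obtained from such an $r$ by applying $l$ brackets, with $0\le l\le p-2$. We have
\[
|r'|=|r|+l(n+k)\le(p-1)(n+k)<N .
\]

If $|r'|=0$, then $r'=p$ and $\theta(r')=0$. The only other degree below $N$ in which $M_*$ is nonzero is $N/2$, and only for odd $p$. If $|r'|=N/2$, then
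\[
2|r|=(p-2l)(n+k)-k .
\]
Since $0\le|r|\le n+k$, this forces $p-2l=1$ and $|r|=n/2$. But $n/2=(2p+1)q/2$ is not a multiple of $q$. So $\theta(r')=0$ in all cases.
\end{proof}

\section{Iterated bar constructions}\label{sec:bar}

\subsection{The bar spectral sequence in a range}

In this section $A$ is a connected augmented $H$-algebra of finite type, and $BA=H\wedge_AH$. We write $\sigma$ for the suspension from the augmentation ideal of $\pi_*A$ to $\pi_{*+1}BA$. Its image consists of primitives.

If $A$ is an $E_j$-algebra, then $BA$ is an $E_{j-1}$-algebra. For $j\ge2$, the bar spectral sequence
\[
\Tor^{\pi_*A}_{s,t}(\F_p,\F_p)\Rightarrow\pi_{s+t}BA
\]
is a spectral sequence of Hopf algebras \cite{BM11,BM13}.

We call a graded algebra \emph{exterior through degree $d$} if, modulo elements of degree greater than $d$, it agrees with an exterior algebra on generators of odd degree. We define \emph{polynomial through degree $d$} in the same way, using generators of even degree.

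\begin{lem}\label{lem:bar}
\begin{enumerate}
\item Suppose $\pi_*A$ is exterior through degree $d$. Then, through degree $d+1$, $\pi_*BA$ is even, its associated graded is a divided power coalgebra, and $\sigma$ identifies the indecomposables of $\pi_*A$ with its primitives.
\item Suppose $A$ is an $E_2$-algebra and $\pi_*A$ is polynomial through degree $d$. Then $\pi_*BA$ is exterior through degree $d+1$, on the suspensions of the generators.
\end{enumerate}
\end{lem}

\begin{proof}
The groups $\Tor_{s,t}$ with $t\le d$ are those of the exterior or polynomial algebra. Every differential affecting total degree at most $d+1$ runs between such groups. In the first case they lie in even total degree. In the second they are spanned by products of permanent cycles of filtration $1$. So there are no differentials in this range.

In both cases the primitives of $E^\infty$ lie in filtration $1$. In the second case there are thus no even primitives in the range. Squares and graded commutators of the suspension classes are even primitives, so they vanish.
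\end{proof}

\begin{lem}\label{lem:borel}
Let $K$ be a connected commutative Hopf algebra over $\F_p$ that is even through degree $d$. Let $\theta$ be a ring map out of $K$ such that $\theta(z)^p\ne0$ for every nonzero primitive $z$ with $p|z|\le d$. Then $K$ is polynomial through degree $d$. Moreover, every nonzero primitive in $\ker\theta$ of degree at most $d$ is indecomposable.
\end{lem}

\begin{proof}
A nonzero element of least degree with $z^p=0$ is primitive. Hence the $p$th power map is injective in degrees at most $d/p$, and Borel's structure theorem gives the first claim.

A decomposable primitive is a $p$th power $z^p$ \cite{MM}, and $z$ is primitive by the same injectivity. If $z\neq0$, then $\theta(z^p)\ne0$.
\end{proof}

\subsection{Algebras mapping to the homology of $SU$}

Call an integer $i\ge1$ \emph{superfluous} if $i+1$ is not a power of $p$. We give $SU=B(BU)$ its usual infinite loop structure, so that its deloopings are $BSU$, $B^2SU$ and $B^3SU=BU\langle6\rangle$.

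\begin{prop}\label{prop:even}
Let $A\to H\wedge SU_+$ be a map of connected augmented $E_5$ $H$-algebras of finite type, and let $n\ge1$. Suppose that $\pi_*A$ is exterior through degree $2n+2$ on the following generators:
\begin{itemize}
\item classes $\lambda_i$ of degree $2i+1$, for superfluous $i\le n$, which map to indecomposables of $H_*SU$;
\item a basis of a subspace $Y\subset\pi_{2n+1}A$ which maps to zero in $H_*SU$.
\end{itemize}
Then $\pi_*B^5A$ is even through degree $2n+7$, and $\sigma^5$ is injective on $Y$.
\end{prop}

\begin{proof}
Put $K_j=\pi_*B^jA$, and write $\theta\colon K_j\to H_*B^jSU$ for the induced maps. The algebra $H_*SU$ is exterior and $H_*BSU$ is polynomial. By Lemma~\ref{lem:bar}, $\sigma$ is injective on the indecomposables of the first and $\sigma^2$ is injective on those of the second.

\emph{The first bar construction.} Through degree $2n+3$, $K_1$ is even and its primitives are spanned by the $\sigma\lambda_i$ and $\sigma Y$. A nonzero primitive with $p|z|\le2n+3$ is a multiple of some $\sigma\lambda_i$, so it has nonzero image in the polynomial ring $H_*BSU$. By Lemma~\ref{lem:borel}, $K_1$ is polynomial through degree $2n+3$, and $\sigma Y$ injects into its indecomposables.

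The Poincar\'e series shows that, in degrees $2j\le2n$, $K_1$ has one generator for each $j$ that is not a power of $p$, and no others. We claim that these generators map to indecomposables of $H_*BSU$.

Write $j=p^aj_0$ with $j_0>1$ prime to $p$. Choose $\gamma\in K_1$ detected by the $p^a$th divided power of $\sigma\lambda_{j_0-1}$. Its $p^a$-fold reduced coproduct is $(\sigma\lambda_{j_0-1})^{\otimes p^a}$. So the $a$th iterate of the Verschiebung sends $\theta(\gamma)$ to $\theta(\sigma\lambda_{j_0-1})$. This is a nonzero primitive of degree $2j_0$, and it is indecomposable because $p\nmid j_0$. The Verschiebung preserves decomposables, so $\theta(\gamma)$ is indecomposable, as claimed.

\emph{The second and third.} By Lemma~\ref{lem:bar}, $K_2$ is exterior through degree $2n+4$. Through degree $2n+5$, $K_3$ is even and $\sigma^2$ identifies the indecomposables of $K_1$ with its primitives.

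A nonzero primitive with $p|z|\le2n+5$ is thus a multiple of $\sigma^2\gamma$, with $\gamma$ of degree $2j\le 2n$ as above. Dyer--Lashof operations commute with suspension, so
\[
\theta(\sigma^2\gamma)^p=\sigma^2Q^{j+1}\theta(\gamma),
\]
where $Q^{j+1}$ is to be read as $Q^{2j+2}$ when $p=2$.

Since $j$ is not a power of $p$, the infinite loop map $BSU\to BU$ is an isomorphism on indecomposables in degree $2j$. Kochman's formula \cite{Koc} gives $Q^{j+1}b_j\equiv\pm b_{pj+p-1}$ modulo decomposables in $H_*BU=\F_p[b_1,b_2,\dots]$. So $Q^{j+1}\theta(\gamma)$ is indecomposable, and its double suspension is nonzero. By Lemma~\ref{lem:borel}, $K_3$ is polynomial through degree $2n+5$, and $\sigma^3Y$ injects into its indecomposables.

\emph{The fourth and fifth.} By Lemma~\ref{lem:bar}, $K_4$ is exterior through degree $2n+6$, and $K_5$ is even through degree $2n+7$. The suspension is injective on indecomposables at both steps.
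\end{proof}

\section{Application to the Brown--Peterson spectrum}\label{sec:app}

\subsection{Nonexistence}\label{sec:no}

\begin{proof}[Proof of Theorem~\ref{thm:no}]
Suppose $R$ is an $E_k$-algebra whose underlying spectrum is $\tau_{\le N}BP^\wedge_p$. By Proposition~\ref{prop:cells} there is an $E_k$-map $f\colon W\to R$.

The ring map $BP\to W\to R$ is an isomorphism on $H^0(-;\F_p)$. The cohomology of $BP$ is cyclic over the Steenrod algebra, and through degree $N+1$ the cohomology of $R$ has the same finite dimensions. So this map identifies $R$ with $\tau_{\le N}BP^\wedge_p$ as a homotopy ring spectrum.

It follows that $f$ is surjective on homotopy, and that $R_*$ is polynomial on the $f(v_n)$ through degree $N$. We obtain a ring map $R\to M$ as in Section~\ref{sec:centers}. We also obtain a map $g\colon W_*\to\bar R$ as in Section~\ref{sec:power}, with $\bar g=\bar f$.

The element $y_{p+1}$ has weight $2p+1$. Hence $f(y_{p+1})=f(c)$ for some $\Z_p$-linear combination $c$ of $v_1^{2p+1}$ and $v_1^pv_2$. We have $\sigma(c)\in IU_*$ because $\sigma$ is a derivation, and $\sigma(y_{p+1})\in IU_*$ by Lemma~\ref{lem:rigid}. Applying Proposition~\ref{prop:top} to $y_{p+1}-c$ gives
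\[
\bar f(Q_my_{p+1})=\bar f(Q_mc).
\]
Each monomial of $c$ has at least $e$ factors of positive degree. By the Cartan formula, the right side lies in $(u^e)=0$. For odd $p$ this contradicts Theorem~\ref{thm:identity}.

For $p=2$, the element $f(y_4)$ is a combination of $v_1^6$, $v_1^3v_2$ and $v_2^2$. The same argument, using the first part of Proposition~\ref{prop:top}, gives $\bar f(Q_3y_4)=0$. This again contradicts Theorem~\ref{thm:identity}.

Finally, completion and truncation preserve $E_k$-structures. For $n\geq h$, a generalized $BP\langle n\rangle$ agrees with $BP$ below degree $|v_{h+1}|>N$. This gives the remaining assertions.
\end{proof}

\subsection{Existence}\label{sec:yes}

We now write $MU$ for $MU_{(p)}$. Choose polynomial generators $x_i\in MU_{2i}$ such that $x_{p^j-1}=v_j$ is the image of the Hazewinkel generator under the standard map $BP\to MU$. The mod-$p$ Hurewicz image of $x_i$ is indecomposable when $i$ is superfluous, and that of $v_j$ is zero \cite[\S3.1]{Rav}.

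\begin{proof}[Proof of the first part of Theorem~\ref{thm:yes}]
We construct a tower of $E_5$ $MU$-algebras $R_n$, starting from $R_0=H\Z_{(p)}$. The unit will identify $\pi_*R_n$ with the quotient of $MU_*$ by the superfluous generators and the elements of degree greater than $2n$. At stage $n$ we allow ourselves to change $x_n$ by decomposables.

Suppose $R=R_{n-1}$ has been constructed. Let $\Pi\subset MU_{2n}$ be the span of the monomials in the $v_j$, and put $A=H\wedge_{MU}R$. The Thom isomorphism $H\wedge MU\simeq H\wedge BU_+$ of $E_\infty$-algebras gives a map of augmented $E_5$ $H$-algebras
\[
A\to H\wedge_{MU}H\to H\wedge_{H\wedge MU}H\simeq H\wedge SU_+ .
\]

An element $a\in MU_{2i}$ that vanishes in $R$ lifts uniquely to $\pi_{2i+1}(R/MU)$, where $R/MU$ is the cofiber of the unit. It thus defines a class $s(a)\in\pi_{2i+1}A$. Up to sign, the image of $s(a)$ in $H_*SU$ is the suspension of the Hurewicz image of $a$. So the classes $\lambda_i=s(x_i)$, for superfluous $i$, map to indecomposables, and $Y=s(\Pi)$ maps to zero.

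Let $T$ be the smash product over $MU$ of the modules $MU/x_i$ for superfluous $i$. Multiplication in $R$ gives a module map $T\to R$ that identifies $R$ with $\tau_{\le2n-2}T$. It sends a basis of $\pi_*(H\wedge_{MU}T)$ to the products of distinct $\lambda_i$. These are linearly independent, because their images in $H_*SU$ are.

The fiber of $T\to R$ has $\pi_{2n}=\Pi$, which is free, and $\pi_{2n+1}=0$. Applying $H\wedge_{MU}-$ to this fiber therefore gives $\Pi/p$ in degree $2n$ and zero in degree $2n+1$. The long exact sequence shows that, through degree $2n+2$, $\pi_*A$ is the direct sum of $Y\cong\Pi/p$ and the span of the products of distinct $\lambda_i$. In even degrees in this range it injects into $H_*SU$, so the squares $\lambda_i^2$ vanish there. Thus Proposition~\ref{prop:even} applies to $A$.

Let $\mathcal Q$ be the derived $E_5$-indecomposables of the augmented $H\Z_{(p)}$-algebra $H\Z_{(p)}\wedge_{MU}R$. It has finite type, and $\Sigma^5\mathcal Q/p$ is the reduced part of $B^5A$ \cite{BM11,Fra}. The natural map
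\[
\nu\colon MU_{2n}=\pi_{2n+1}(R/MU)\to\pi_{2n+1}\mathcal Q
\]
lifts $\sigma^5s$. By Proposition~\ref{prop:even}, $\pi_{2n+2}(\mathcal Q/p)=0$, so $\pi_{2n+1}\mathcal Q$ is free. By the same proposition, $\nu|_\Pi$ is injective mod $p$. Hence there is a homomorphism $\kappa\colon\pi_{2n+1}\mathcal Q\to\Pi$ such that $\kappa\nu$ is the identity on $\Pi$.

Realize $\kappa$ by a module map $\mathcal Q\to\Sigma^{2n+1}H\Pi$. This classifies a square-zero extension $R_n\to R$ of $E_5$ $MU$-algebras with fiber $\Sigma^{2n}H\Pi$. In degree $2n$, the unit of $R_n$ is $\pm\kappa\nu$. Being a ring map, it kills all multiples of the earlier superfluous generators. If $n$ is superfluous, replace $x_n$ by $x_n-\kappa\nu(x_n)$. This completes the induction.

The limit $R_\infty$ of the tower is an $E_5$ $MU$-algebra with homotopy ring $\Z_{(p)}[v_1,v_2,\dots]$. The map of homotopy ring spectra $BP\to MU\to R_\infty$ is therefore an equivalence.
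\end{proof}

\subsection{Sharpness over $MU$ at the prime $2$}\label{sec:sharp}

The following is a relative form of the argument in \cite[Remark 4.4.7]{Law}.

\begin{proof}[Proof of the second part of Theorem~\ref{thm:yes}]
Suppose $R$ is an $E_6$ $MU$-algebra whose underlying spectrum is $BP$, with $p=2$. As in Section~\ref{sec:no}, the composite $BP\to MU\to R$ is an equivalence. We may therefore choose the superfluous generators in the kernel of the unit. Then $\pi_*(H\wedge_{MU}R)$ is spanned by products of the classes $s(x_i)$ with $i$ superfluous.

Its image in $\pi_*(H\wedge_{MU}H)$ contains $\sigma x_2$, and it contains no indecomposable of degree $15$ because $7$ is not superfluous. The operation $Q^{10}$ on a class of degree $5$ is the top operation for $E_6$-algebras, so this image is closed under it. But $Q^{10}(\sigma x_2)\equiv\sigma x_7$ modulo decomposables \cite[Corollary 4.4.6]{Law}, which is a contradiction.
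\end{proof}

\end{document}
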